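\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}{Proposition}
\newtheorem{Lemma}{Lemma}
\newtheorem{Corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}{Definition}
\newtheorem{Remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\DD}{\mathbb D}
\newcommand{\LL}{\mathbb L}
\newcommand{\M}{\mathcal M}
\newcommand{\CO}{\mathcal O}
\newcommand{\CP}{\mathcal P}
\newcommand{\CL}{\mathcal L}
\newcommand{\CE}{\mathcal E}
\newcommand{\CV}{\mathcal V}
\newcommand{\cG}{{\check G}}
\newcommand{\cH}{{\check H}}
\newcommand{\cM}{{\check M}}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fa}{\mathfrak a}
\DeclareMathOperator{\Bun}{Bun}
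\DeclareMathOperator{\LS}{LS}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\IC}{IC}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator{\CT}{CT}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\QCoh}{QCoh}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Langlands duality for real Higgs bundles]{Langlands duality for real Higgs bundles:\\ the support of the dual brane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every real form of a complex semisimple group, we determine the support of the geometric Langlands transform of the $(B,A,A)$-brane of real Higgs bundles. It is the image of an explicit union of components of the moduli space of the Nadler group, and of the whole of that moduli space when the group is adjoint. This proves the conjecture of Baraglia and Schaposnik in its de Rham form. As an application, we determine which Hecke eigensheaves with irreducible eigenvalue have a non-zero period along a symmetric subgroup.
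\end{abstract}

\maketitle

\section{Introduction}

A real form $G_\R$ of a complex semisimple group $G$ determines a complex Lagrangian in the moduli space of $G$-Higgs bundles on a compact Riemann surface $\Sigma$ of genus $g\ge2$. In the language of Kapustin and Witten \cite{KW} this is a $(B,A,A)$-brane, and Langlands duality should carry it to a $(B,B,B)$-brane for the dual group $\cG$. Baraglia and Schaposnik conjectured in \cite{BS1} that the support of the dual brane is the moduli space of the subgroup $\cH\subset\cG$ which Nadler \cite{Na} attaches to $G_\R$. They returned to the conjecture in \cite{BS2}, where they made it explicit for $SO(p+q,p)$ and noted the main obstacle: the brane often lies entirely over the singular locus of the Hitchin fibration. In this paper we prove the conjecture for all real forms, in the setting where Langlands duality is now a theorem. That setting is reviewed in Section~\ref{s:branes}.
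\smallbreak

\noindent{\bf The support of the dual brane (Sections~\ref{s:upper}--\ref{s:general}).}
Following \cite{KW}, we regard $A$-branes as $D$-modules on $\Bun_G$ and $B$-branes as sheaves on the stack of $\cG$-local systems. The duality is then the geometric Langlands equivalence $\LL$ of \cite{GLC,GLC2,GLC3}. Let $K\subset G$ be the complexification of a maximal compact subgroup of $G_\R$. The stack of $G_\R$-Higgs bundles is the conormal stack of $\Bun_K\to\Bun_G$, and the $D$-module quantizing it is the \emph{period sheaf} $\CP_K$. The support of the dual brane $\LL(\CP_K)$ is a closed subset of the moduli space $\M_\cG$ of semisimple local systems, or equivalently of polystable Higgs bundles. Our main result, Theorem~\ref{t:main}, says that this subset is
\begin{equation}\label{e:main}
\{\sigma\in\M_\cG\ :\ \sigma\text{ reduces to }\cH,\text{ and }c(\sigma)\text{ is trivial on }Z(G)\cap K\}.
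\end{equation}
Here $c(\sigma)\in\pi_1(\cG)=\Hom(Z(G),\C^*)$ is the topological type. The second condition only selects connected components, and it is vacuous when $G$ is adjoint. The proof has three parts.
\begin{itemize}
\item \emph{An upper bound (Section~\ref{s:upper}).} We make the ring $\C[\cG/\cH]$ act on $\CP_K$ by local operators which can be moved along $\Sigma$. This forces local systems in the support to reduce to $\cH$.
\item \emph{A lower bound for basic real forms (Sections~\ref{s:basic}--\ref{s:lower}).} For most quasi-split forms, a non-abelian theta function on $\Bun_K$ gives a section of $\CP_K$ at the critical level. The real Hitchin map shows that Gaudin operators at $\frac12\dim\M_\cH$ points act freely on this section. The points and the eigenvalues of the operators are Darboux coordinates, so the support has dimension at least $\dim\M_\cH$.
\item \emph{Reduction to basic real forms (Section~\ref{s:general}).} For any real form, the period sheaf of a basic form with the same Hitchin base appears in a constant term of $\CP_K$.
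\end{itemize}

Earlier evidence for the conjecture came from the Hitchin fibration. Hitchin \cite{Hi} proposed a dual brane for $U(m,m)$ by dualizing smooth fibres, further real forms were examined in \cite{Br,BBS}, and several symmetric and spherical examples were treated by Fourier--Mukai methods in \cite{HLM}. In the de Rham setting, Ben-Zvi, Sakellaridis and Venkatesh \cite{BZSV} conjecture a formula for $\LL(\CP_K)$ for a class of spherical varieties which contains some, but not all, symmetric spaces. Global results on their conjecture concern particular periods: see Feng and Wang \cite{FW}, and the recent work of Chen and Wang \cite{CW} on the Gross--Prasad period, which also uses periods of differential operators. The local conjecture for linear periods is the subject of \cite{CDMN}.

The algebra of local operators in Section~\ref{s:upper} is the Plancherel algebra of \cite{BZSV}, and the idea of letting it act on the period sheaf is theirs (see also \cite{LW}). We show that Luna's slice theorem and the results of \cite{GN,CN} give enough of its structure, so that no local conjecture is needed. The Darboux coordinates of Section~\ref{s:lower} are a form of separation of variables \cite{Sk,Iw}; see \cite{DDX} for a recent use of this technique in the Langlands program.
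\smallbreak

\noindent{\bf Periods of Hecke eigensheaves (Section~\ref{s:general}).}
Let $F_\sigma$ be the Hecke eigensheaf of an irreducible local system $\sigma$. Theorem~\ref{t:periods} shows that $H^*_c(\Bun_K,F_\sigma)\neq0$ if and only if $\sigma$ lies in \eqref{e:main}. For every symmetric space, this is a geometric form of the principle \cite{SV} that distinguished automorphic forms are functorial lifts from the dual group of $G/K$.
\smallbreak

\noindent{\bf Orthogonal Higgs bundles (Section~\ref{s:remarks}).}
For $SO(p+q,p)$ we obtain the supports predicted in \cite{BS2}, with one correction: when $q$ is even, only the component with $w_2=0$ occurs. Our results concern the support. We do not construct a hyperholomorphic structure on the dual brane, nor a Fourier--Mukai transform over singular Hitchin fibres.

\section{Real branes and the Langlands transform}\label{s:branes}

We write $\omega$ for the canonical bundle of $\Sigma$. All functors are derived, $D(Y)$ is the category of $D$-modules on $Y$, and $\DD_Y$ is the dualizing $D$-module. We fix a non-empty affine open subset $\Sigma^\circ\subset\Sigma$ with an \'etale coordinate $z$.

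\subsection{Higgs bundles for real forms}
Let $G$ be connected and semisimple, and let $\theta$ be an involution of $\fg$ with eigenspace decomposition $\fg=\fk\oplus\fm$. We name the pair $(\fg,\theta)$ after the corresponding real form. A \emph{symmetric subgroup} is an algebraic subgroup $K\subset G$ with Lie algebra $\fk$. It is reductive, its adjoint action commutes with $\theta$, and it has finite index in the normalizer $K^{\max}$ of $\fk$.

A Higgs bundle for the real form is a $K$-bundle $E$ together with $\varphi\in H^0(\Sigma,\fm_E\otimes\omega)$. By Serre duality, such pairs are the conormal vectors of the morphism $\pi:\Bun_K\to\Bun_G$. This morphism is affine and of finite type, because $G/K$ is affine.

\begin{Definition}
The \emph{period sheaf} is $\CP_K=\pi_*\DD_{\Bun_K}\in D(\Bun_G)$. We write $\Bun_K^0$ for the component of the trivial bundle, and $\CP^0_K$ for the corresponding direct summand of $\CP_K$.
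\end{Definition}

Let $\fa\subset\fm$ be a Cartan subspace and $W$ the little Weyl group. By Kostant and Rallis \cite{KR}, $\C[\fm]^{K}=\C[\fa]^W$ is a polynomial ring, with generators of degrees $d_1,\dots,d_r\ge2$. At a regular element $y\in\fm$, the differentials of the generators are independent and have common kernel $[\fk,y]$. The map $\fm\to\fa/W$ is equidimensional, regular elements are dense in every fibre, and the general fibre consists of regular elements. Hence the non-regular elements have codimension at least two. The real Hitchin base is
\[
\mathcal A=\bigoplus_iH^0(\Sigma,\omega^{d_i}),\qquad N:=\dim\mathcal A=(g-1)\sum_i(2d_i-1).
\]

\subsection{The Nadler group and its local systems}
For a connected reductive group $\Gamma$, let $\LS_\Gamma$ be the derived stack of de Rham $\Gamma$-local systems on $\Sigma$, and $\M_\Gamma$ the moduli space of semisimple ones. An inclusion of reductive groups induces a finite map of moduli spaces \cite{Si}. If $\Gamma$ is semisimple, the connected components of $\M_\Gamma$ are indexed by $\pi_1(\Gamma)$, and they are irreducible of dimension $(2g-2)\dim\Gamma$ \cite{Li}. A very general point of each component has Zariski dense monodromy, since proper reductive subgroups form countably many conjugacy classes and each contributes a subset of smaller dimension. A local system is \emph{irreducible} if it has no reduction to a proper parabolic subgroup.

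The Nadler group $\cH\subset\cG$ is connected and semisimple, of rank $r$ and with Weyl group $W$ \cite[Table 1 and \S10]{Na}. Therefore
\begin{equation}\label{e:dim}
\dim\M_\cH=2N.
\end{equation}
We write $\iota:\M_\cH\to\M_\cG$ for the natural map. For $c\in\pi_1(\cG)$, we let $\M^c_\cH$ be the union of the components whose image has type $c$.

\subsection{The spectral action and supports}
We use the following results, for any connected reductive group $G$.
\begin{itemize}
\item[(L1)] The category $\QCoh(\LS_\cG)$ acts on the compactly generated category $D(\Bun_G)$. The Hecke functor $T_V:D(\Bun_G)\to D(\Bun_G\times\Sigma)$, defined by the Satake sheaf $\IC_V$ of a representation $V$ of $\cG$, is $F\mapsto\CE_V\star F$, where $\CE_V$ is the universal local system. A continuous functor which commutes with the Hecke functors at all finite sets of points is linear for the action \cite[\S4]{Ga}. There is a linear equivalence $\LL:D(\Bun_G)\to\operatorname{IndCoh}_{\rm Nilp}(\LS_\cG)$ \cite{GLC}. The irreducible locus is a smooth Deligne--Mumford stack when $G$ is semisimple, and there the target of $\LL$ is $\QCoh$.
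\item[(L2)] Let $Q$ be a parabolic subgroup with Levi quotient $M$. The constant term $\CT$ is $!$-pullback to $\Bun_Q$ followed by $*$-pushforward to $\Bun_M$. Under $\LL$ it corresponds to pull-push along $\LS_\cG\leftarrow\LS_{\check Q}\to\LS_\cM$, up to twists by graded line bundles and by a $Z(\cM)$-local system \cite[\S15.1]{GLC3}.
\item[(L3)] An object is \emph{cuspidal} if its constant terms vanish for all proper $Q$. If $G$ is semisimple, there is a quasi-compact open substack $j:U\hookrightarrow\Bun_G$ such that $j_!j^*F=F=j_*j^*F$ for every cuspidal $F$ \cite[\S1.4]{DG}. We enlarge $U$ so that it contains the trivial bundle.
\end{itemize}

For an open subset $O\subset\M_\cG$, let $e_O\in\QCoh(\LS_\cG)$ be the direct image of the structure sheaf of the preimage of $O$. We write $e_{\rm irr}$ when $O$ is the irreducible locus.

\begin{Definition}
The \emph{support} $\Supp F$ of $F\in D(\Bun_G)$ is the complement of the largest open set $O$ with $e_O\star F=0$. By (L1), it is the support of $\LL(F)$ over $\M_\cG$.
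\end{Definition}

\begin{Lemma}\label{l:support}
Supports have the following properties.
\begin{enumerate}
\item If $F$ and $F'$ have disjoint supports, then $\RHom(F,F')=0$.
\item The support of $\CT(F)$ lies in a central translate of the preimage of $\Supp F$ in $\M_\cM$. If $F=e_{\rm irr}\star F$, then $F$ is cuspidal. This applies when $\Supp F$ consists of irreducible points.
\item Let $G_1\to G_2$ be an isogeny onto the derived group. Let $\phi:\Bun_{G_1}\to\Bun_{G_2}$ be the induced map, possibly followed by a twist by a $Z(G_2)^\circ$-bundle. Then $\Supp\phi^!F$ lies in the closure of the image of $\Supp F$ in $\M_{\cG_1}$.
\end{enumerate}
\end{Lemma}
\begin{proof}
The functor $e_O\star$ is a localization, and $F'=e_O\star F'$ whenever $\Supp F'\subset O$. Taking for $O$ the complement of $\Supp F$ gives (1). Part (2) follows from (L2). For (3), the affine Grassmannian of $G_1$ is a union of components of the reduced affine Grassmannian of $G_2$. So the Hecke correspondences of $G_1$ are pulled back from those of $G_2$, and $\phi^!$ is $\QCoh(\LS_{\cG_1})$-linear.
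\end{proof}

For $G$ semisimple and $\sigma$ irreducible, let $F_\sigma$ be the object whose transform is the skyscraper sheaf at $\sigma$. It generates, under colimits and shifts, all objects with support $\{\sigma\}$.

\begin{Definition}
An irreducible local system $\sigma$ is \emph{distinguished} by $\CP\in D(\Bun_G)$ if $\RHom(F_\sigma,\CP)\ne0$. Equivalently, $\RHom(F,\CP)\neq0$ for some $F$ with support $\{\sigma\}$.
\end{Definition}

By Lemma~\ref{l:support}(1), distinguished local systems lie in $\Supp\CP$.

\section{An upper bound for the support:\\ local operators on the period sheaf}\label{s:upper}

We first construct an algebra of operators on $\CP_K$, then find a copy of $\C[\cG/\cH]$ inside it, and finally move the operators along the curve.

\subsection{The algebra of local operators}
Let $i:\Gr_K\hookrightarrow\Gr_G$ be the closed embedding of affine Grassmannians, and let $L^+K=K(\C[[z]])$. For a representation $V$ of $\cG$, put
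\[
A(V)=H^*_{L^+K}(\Gr_K,i^!\IC_V).
\]
A class $a\in A^n(V)$ is an equivariant morphism to $\IC_V[n]$ from the constant sheaf of a sufficiently large closed subvariety of $\Gr_K$. We multiply two classes by forming their twisted product on the convolution space and pushing forward. As in \cite{BFN}, this gives associative products $A(V)\otimes A(V')\to A(V\otimes V')$. Hence
\[
\mathbf A=\bigoplus_{V\text{ irreducible}}V^*\otimes A(V)
\]
is a graded algebra with an action of $\cG$, and $\mathbf A^{\cG}=H^*(BK)$. For irreducible $V$, let $|V|$ be the parity of the dimension of the support of $\IC_V$. The next lemma is a version of the commutativity proved in \cite{BFN,CN}.

\begin{Lemma}\label{l:comm}
For $a\in V^*\otimes A^n(V)$ and $a'\in V'^*\otimes A^{n'}(V')$ we have $aa'=(-1)^{nn'+|V||V'|}a'a$.
\end{Lemma}
\begin{proof}
Let $\IC_{V,V'}$ be the fusion sheaf on the Beilinson--Drinfeld Grassmannian over $\mathbb A^2$. The two convolution spaces over $\mathbb A^2$ give two morphisms from the constant sheaf of the Grassmannian of $K$ to $\IC_{V,V'}[n+n']$. With the Koszul sign inserted, both equal the external product of the two classes away from the diagonal $\Delta$. On $\Delta$ they restrict to the two products, compared through the fusion constraint.

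Their difference factors through $\Delta_*\Delta^!\IC_{V,V'}[n+n']$. Since $\IC_{V,V'}$ is universally locally acyclic over $\mathbb A^2$, the map $\Delta^!\IC_{V,V'}\to\Delta^*\IC_{V,V'}$ is multiplication by the Euler class of the diagonal, which is zero. So the two restrictions to $\Delta$ agree. Finally, the fusion constraint differs from that of $\operatorname{Rep}(\cG)$ by $(-1)^{|V||V'|}$ \cite[\S6]{MV}.
\end{proof}

Let $\mathcal Z$ be the ind-stack of triples consisting of a point $x\in\Sigma^\circ$, a $G$-bundle on $\Sigma$, and a reduction to $K$ over $\Sigma\setminus x$. It contains $k:\Bun_K\times\Sigma^\circ\hookrightarrow\mathcal Z$ as a closed substack. Let $\delta$ be the constant perverse sheaf on this substack. The functors $T_V$ act on $\mathcal Z$ by modifying the bundle at $x$, and they commute with direct image to $\Bun_G\times\Sigma^\circ$.

The part of the Hecke correspondence with both ends in $\Bun_K\times\Sigma^\circ$ is the Hecke stack of $K$. Using $z$, it is the twisted product of $\Bun_K\times\Sigma^\circ$ with $\Gr_K$. Let $h$ be its other projection to $\Bun_K\times\Sigma^\circ$. Proper base change gives
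\begin{equation}\label{e:bc}
k^!T_V\delta=h_*(\delta\,\tilde\boxtimes\,i^!\IC_V),\qquad k^*T_V\delta=h_*(\delta\,\tilde\boxtimes\,i^*\IC_V).
\end{equation}
Since $h^*\delta=\delta\,\tilde\boxtimes\,\C$, a class $a\in A^n(V)$ defines by adjunction a morphism
\[
\tilde a:\delta\to T_V\delta[n].
\]
The composite of two Hecke correspondences is the twisted product with the convolution space. So products of classes correspond to composites of these morphisms. Pushing forward to $\Bun_G\times\Sigma^\circ$ and using (L1), we obtain morphisms
\begin{equation}\label{e:op}
\CP_K\boxtimes\DD_{\Sigma^\circ}\longrightarrow(\CE_V|_{\Sigma^\circ})\star\CP_K[n],
\end{equation}
which are natural in $V$ and compatible with products.

\subsection{Comparison with the Nadler group}
The complex $T_V\delta$ is semisimple by the decomposition theorem. We restrict it to the part of $\mathcal Z$ where the associated $\pi_0(K)$-torsor is trivial, and put $\operatorname{Conv}(V)=\bigoplus_n{}^pH^n(T_V\delta)$. Gaitsgory and Nadler prove the following \cite[\S1.2]{GN}. The simple constituents of the sheaves $\operatorname{Conv}(V)$ are intersection complexes with constant Hecke equivariant coefficients. Under fusion, their direct sums form a tensor category with unit $\delta$. This is the category of representations of a connected reductive subgroup of $\cG$, and $\operatorname{Conv}$ is the restriction functor. By Chen and Nadler \cite{CN}, the subgroup is $\cH$. In particular,
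\begin{equation}\label{e:GN}
\Hom(\delta,\operatorname{Conv}(V))=V^{\cH},
\end{equation}
and fusion corresponds to the tensor product of invariant vectors.

\begin{Proposition}\label{p:surj}
Taking perverse cohomology of $\tilde a$ defines a surjective $\cG$-equivariant algebra homomorphism
\[
\varepsilon:\mathbf A\to\bigoplus_VV^*\otimes V^\cH=\C[\cG/\cH]
\]
whose kernel is a graded ideal.
\end{Proposition}
\begin{proof}
The kernel is graded because $A^n(V)$ maps to the summand ${}^pH^n$.

With two marked points, classes $a$ and $a'$ give a morphism $\delta\to T_{V,V'}\delta[n+n']$ over $\Sigma^\circ\times\Sigma^\circ$. It is the external product of $\tilde a$ and $\tilde a'$ off the diagonal, and it is the morphism attached to $aa'$ on the diagonal. The target is universally locally acyclic over $\Sigma^\circ\times\Sigma^\circ$. So its perverse cohomology sheaves are middle extensions from the complement of the diagonal, and they commute with shifted restriction to the diagonal. Middle extension followed by restriction is the fusion product. Hence $\varepsilon$ is multiplicative.

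For surjectivity, let $\Gr'$ be the fibre of $h$ over the trivial bundle. It is ind-projective, and its quotient by $L^+K$ is the local Hecke stack $L^+K\backslash\Gr_K$. Thus $A(V)=H^*_{L^+K}(\Gr',i^!\IC_V)$. Both complexes in \eqref{e:bc} are locally constant, and the natural map between them is given on stalks by
\begin{equation}\label{e:form}
H^n(\Gr',i^!\IC_V)\to H^n(\Gr',i^*\IC_V).
\end{equation}
Let $\mathcal I$ be a simple constituent of $T_V\delta$ which is not supported on the image of $k$. Then $k^!\mathcal I$ lies in positive perverse degrees and $k^*\mathcal I$ in negative perverse degrees. Both are locally constant, so $\mathcal I$ contributes zero to \eqref{e:form}. The image of \eqref{e:form} is therefore $\Hom(\delta,{}^pH^n(T_V\delta))$. The map $\varepsilon$ forgets equivariance and then applies \eqref{e:form}.

Normalize $\IC_V$ to be pure of weight zero. The source of \eqref{e:form} has weights $\ge n$ and the target has weights $\le n$. By strictness, the image is that of the weight $n$ subspace of the source. This subspace survives in the spectral sequence with $E_2^{s,t}=H^s(BK^\circ)\otimes H^t(\Gr',i^!\IC_V)$, because the differentials leaving $E^{0,n}$ land in weights $\ge n+1$. So every element of the image lifts to an $L^+K^\circ$-equivariant class. The group $\pi_0(K)$ acts trivially on the image, since the coefficients are constant. Averaging over it gives a lift to $A^n(V)$.
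\end{proof}

\begin{Remark}
In \cite{CN} the fixed group of $\theta$ is assumed connected, which holds when $G$ is simply connected. This is harmless. The description of $V^\cH$ as the image of \eqref{e:form} shows that the connected group of \cite{GN} depends only on $K^\circ$ and is compatible with isogenies, as is the group of \cite{Na}.
\end{Remark}

\begin{Proposition}\label{p:section}
The homomorphism $\varepsilon$ has a $\cG$-equivariant section which is a homomorphism of algebras.
\end{Proposition}
\begin{proof}
By Lemma~\ref{l:comm}, an element of $V^*\otimes A^n(V)$ with $n\not\equiv|V|$ has square zero, so it is killed by $\varepsilon$. The summands with $n\equiv|V|$ form a commutative subalgebra. Inside it, choose a finitely generated, graded, $\cG$-stable subalgebra which surjects onto $\C[\cG/\cH]$, and let $Y$ be its spectrum.

The reductive group $\Gamma=\cG\times\C^*$ acts on $Y$, with $\C^*$ acting through the grading. We have $\C[Y]^\Gamma=H^0(BK)=\C$, and $\cG/\cH\subset Y$ is a closed $\Gamma$-orbit. Embed $Y$ equivariantly in a representation of $\Gamma$. Then $Y$ lies in a single scheme-theoretic fibre of the quotient map. By Luna's slice theorem \cite{Lu}, this fibre is a homogeneous bundle over its closed orbit. So there is an equivariant retraction $Y\to\cG/\cH$, and pullback along it is the required section.
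\end{proof}

\subsection{Reduction of the structure group}
We state the upper bound for families, since this form is needed in Section~\ref{s:lower}.

\begin{Theorem}\label{t:upper}
Let $S=\Spec B\to\LS_\cG$ be an affine derived scheme with $H^0(B)$ of finite type over $\C$. Let $\Phi:D(\Bun_G)\to\QCoh(S)$ be an exact functor which is linear over the perfect complexes on $\LS_\cG$. Suppose that $f\in H^0(B)$ vanishes at every closed point whose local system reduces to $\cH$. Then a power of $f$ annihilates the cohomology of $\Phi(\CP_K)$. Moreover,
\[
\Supp\CP_K\subset\iota(\M_\cH).
\]
\end{Theorem}
\begin{proof}
Fix $x\in\Sigma^\circ$, and let $V_x$ be the vector bundle on $S$ given by the fibre of $\CE_V$ at $x$. By Proposition~\ref{p:section} and \eqref{e:op}, each $v\in V^\cH$ gives a morphism
\[
a_x(v):\Phi(\CP_K)\to V_x\otimes\Phi(\CP_K),
\]
which may have components in several degrees. The algebra $B_\cH=\bigoplus_VH^0(S,V_x^*)\otimes V^\cH$ is the coordinate ring of the scheme of reductions to $\cH$ of the fibre at $x$. The formula $\xi\otimes v\mapsto\xi\circ a_x(v)$ makes the total cohomology of $\Phi(\CP_K)$ a $B_\cH$-module, extending its $H^0(B)$-module structure.

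Since \eqref{e:op} is a morphism of $D$-modules over $\Sigma^\circ$ with constant source, its fibre at $x$ factors through $R\Gamma_{\rm dR}(\Sigma^\circ,\CE_V)\star\CP_K$. The complex $R\Gamma_{\rm dR}(\Sigma^\circ,\CE_V)$ is perfect, so $a_x(v)$ factors in the same way. Let $C_V$ be the dual of this complex, pulled back to $S$. It is connective, and the map $H^0(S,V_x^*)\to H^0(C_V)$ is surjective. At a closed point, this map is dual to the evaluation of horizontal sections at $x$. If $\xi$ is in its kernel, then $\xi\circ a_x(v)=0$. So the ideal $J\subset B_\cH$ generated by these elements $\xi\otimes v$ acts by zero.

A closed point of $\Spec(B_\cH/J)$ consists of a point of $S$, with local system $\sigma$, and a reduction of $\sigma_x$ to $\cH$. It has the property that every $v\in V^\cH$, viewed in the fibre at $x$, extends to a horizontal section over $\Sigma^\circ$. The group $\pi_1(\Sigma^\circ)$ surjects onto $\pi_1(\Sigma)$, and the reductive group $\cH$ is the stabilizer of a vector. So the monodromy of $\sigma$ lies in $\cH$. By the Nullstellensatz $f$ is nilpotent in $B_\cH/J$, which proves the first claim.

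Now let $C\in D(\Bun_G)$ be compact. The inner Hom functor $\underline{\Hom}(C,-)$ with values in $\QCoh(\LS_\cG)$ is continuous and linear. Let $O$ be the complement of $\iota(\M_\cH)$. Applying the first claim with $f=1$ on smooth affine charts, we see that $\underline{\Hom}(C,\CP_K)$ vanishes over $O$. Hence $\RHom(C,e_O\star\CP_K)=0$ for every compact $C$, and $e_O\star\CP_K=0$.
\end{proof}

\begin{Remark}
The same proof applies to every reductive spherical subgroup $K\subset G$, with $\cH$ the group of \cite{GN}. The theorem also holds for direct summands of $\CP_K$.
\end{Remark}

\section{Basic real forms:\\ theta functions and the Hitchin map}\label{s:basic}

\begin{Definition}
A real form is \emph{basic} if each of its simple factors is split, complex, or one of $\mathfrak{su}(p,p)$, $\mathfrak{so}(p+2,p)$ and $\mathfrak e_{6(2)}$.
\end{Definition}

These are the quasi-split forms with no factor $\mathfrak{su}(p+1,p)$. By \cite{Na}, the corresponding inclusions $\check{\mathfrak h}\subset\check\fg$ are the identity, the diagonal (up to an automorphism of one factor), $\mathfrak{sp}_{2p}\subset\mathfrak{sl}_{2p}$, $\mathfrak{so}_{2p+1}\subset\mathfrak{so}_{2p+2}$ and $\mathfrak f_4\subset\mathfrak e_6$. None lies in a proper parabolic subalgebra, and each integrates to an inclusion of simply connected groups. So for a basic form:
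\begin{equation}\label{e:basic}
\text{$\cH$ lies in no proper parabolic subgroup, and $\pi_1(\cH)\to\pi_1(\cG)$ is injective.}
\end{equation}
In this section and the next, $G$ is simply connected and the real form is basic.

\subsection{Theta functions}
The canonical bundle of $\Bun_G$ has a unique square root. We shall need sections of the line bundle
\[
\CL=\omega_{\Bun_K}\otimes\pi^*\omega_{\Bun_G}^{-1/2}.
\]
For a representation $R$ of $K$, let $\tr_R$ be the quadratic form $\xi\mapsto\tr(\xi^2;R)$ on $\fk$. It is the level of the determinant line bundle $\mathcal D_R=\det R\Gamma(\Sigma,R_E)^{-1}$. If $G$ is simple, the Picard group of $\Bun_G$ has a positive generator $\Theta$. Its level is the basic invariant form $b$, and $\tr_\fg=2h^\vee b$. The level of $\CL$ is
\[
\kappa=\tfrac12\tr_\fg-\tr_\fk .
\]

\begin{Lemma}\label{l:level}
Suppose that the real form is simple and $K$ is connected. Then $\kappa=\ell\, b+\tr_R$ for an integer $\ell\ge0$ and a representation $R:K\to SL(R)$.
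\end{Lemma}
\begin{proof}
The values of $\kappa$ are as follows.
\[
\begin{array}{l|l}
\text{real form}&\kappa\\ \hline
\text{complex}&0\\
\text{split and simply laced}&2b\\
\mathfrak{sp}(2n,\R)&b+\tr_{\chi\oplus\chi^{-1}}\\
\mathfrak{su}(p,p)&2\tr_{\chi\oplus\chi^{-1}}\\
\mathfrak{so}(p+q,p),\ q\in\{1,2\},\ p\ge2&(2-q)b+q\tr_{\C^p}\\
\fg_{2(2)},\ \mathfrak e_{6(2)}&2\tr_{\mathfrak{sl}_2}\\
\mathfrak f_{4(4)}&b+\tr_{\mathfrak{sl}_2}
\end{array}
\]
Here $\chi$ is the determinant of $GL_n$, or of one block of $S(GL_p\times GL_p)$. The representation $\mathfrak{sl}_2$ is an ideal of $\fk$; for $\fg_2$ it is the one belonging to a short root.

The classical entries follow from $\tr_{\mathfrak{so}_n}=(n-2)\tr_{\C^n}$ and $\tr_{\mathfrak{gl}_n}=2n\tr_{\C^n}-\tr_{\chi\oplus\chi^{-1}}$. In the exceptional cases we compute $\kappa$ on each simple ideal of $\fk$, in units of the basic form of that ideal. All embedding indices are $1$, except for the short $\mathfrak{sl}_2\subset\fg_2$, which has index $3$. For the split forms of $\mathfrak e_6,\mathfrak e_7,\mathfrak e_8$ we get $12-10$, $18-16$ and $30-28$. For $\mathfrak{sl}_2\oplus\mathfrak{sl}_2\subset\fg_2$ we get $(4-4,12-4)$. For $\mathfrak{sl}_6\oplus\mathfrak{sl}_2\subset\mathfrak e_6$ we get $(12-12,12-4)$. For $\mathfrak{sp}_6\oplus\mathfrak{sl}_2\subset\mathfrak f_4$ we get $(9-8,9-4)$.
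\end{proof}

For a representation $V$ of $G$ and a point $y\in\Sigma$, we now write $V_y$ for the vector bundle on $\Bun_G$ given by the fibre at $y$, and also for its pullback to $\Bun_K$.

\begin{Proposition}\label{p:theta}
Let $c$ be a character of $Z(G)$ which is trivial on $Z(G)\cap K$. There are distinct points $y_1,\dots,y_m$ and irreducible representations $V_1,\dots,V_m$ of $G$ such that $Z(G)$ acts on $\bigotimes_j V_j$ by $c$, and $\CL\otimes\bigotimes_j(V_j)_{y_j}$ has a non-zero section $s$ over $\Bun^0_K$.
\end{Proposition}
\begin{proof}
We first take $K$ connected, and show that $\CL$ has a non-zero section after pullback to the stack of bundles in $\Bun_K^0$ framed at finitely many points. We may assume that the real form is simple. With the notation of Lemma~\ref{l:level}, put $\CL'=\pi^*\Theta^\ell\otimes\mathcal D_R$.

The first Chern classes of $\CL$ and $\CL'$ are obtained by integrating classes in $H^4(BK,\Z)$ over $\Sigma$. This group is torsion free, because $BK$ is simply connected and $\pi_3(BK)=0$. The two classes have the same level, so they are equal. Hence $\mathcal N=\CL\otimes\CL'^{-1}$ has zero integral Chern class. By \cite{BH}, it lies in the subgroup $\Hom(\pi_1(K),\operatorname{Jac}(\Sigma))$ of $\operatorname{Pic}(\Bun_K^0)$. If $K$ is semisimple, then $\mathcal N$ has finite order, and it is trivial because $H^1(\Bun^0_K,\Z)=0$ and $c_1(\mathcal N)=0$. Otherwise $K$ is a Levi subgroup of $G$ and $\pi_1(K)=\Z$. Then $\mathcal N$ is a product of fibres, at points of $\Sigma$, of line bundles associated to characters of $K$. In both cases $\mathcal N$ becomes trivial after framing.

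The bundle $\CL'$ is pulled back from $\Bun_{G'}$, where $G'=G\times SL(R)$. There it has non-negative level, so it has a non-zero section by the Verlinde formula. The loop group of $G'$ acts transitively on bundles with full level structure at a point $y$, and a central extension acts on the line bundle. So a translate of the section does not vanish at the trivial bundle with its standard level structure. Pulling back, we get a non-zero section of $\CL'$ on $K$-bundles with a finite level structure at $y$. The changes of level structure which preserve the framing form a unipotent group. It acts locally finitely on sections, as one sees by restricting to a quasi-compact open substack. So it fixes a non-zero section, which descends to framed bundles.

Now let $K$ be arbitrary. Framed $K^\circ$-bundles form a union of components of the stack of framed $K^{\max}$-bundles. Extend our section by zero and decompose it under changes of framing. Every representation of $K^{\max}$ embeds in a representation of $G$. We obtain a non-zero section of $\CL\otimes\bigotimes(V_j)_{y_j}$ over $\Bun^0_{K^{\max}}$, with each $V_j$ irreducible.

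The group $Z(G)\subset K^{\max}$ acts trivially on $\omega_{\Bun_{K^{\max}}}$. It also acts trivially on any line bundle over the connected stack $\Bun_G$, since the automorphism group $G$ of the trivial bundle has no characters. So it acts trivially on $\CL$, and hence on $\bigotimes V_j$. Finally, $Z(G)/(Z(G)\cap K)$ acts freely on the affine variety $G/K$. So some irreducible representation of $G$ with central character $c$ has a non-zero $K$-fixed vector. Pull the section back to $\Bun_K^0$ and tensor it with this vector, placed at a new point.
\end{proof}

\subsection{Dominance of the Hitchin map}
Let $\Lambda$ be the stack of real Higgs bundles $(E,\varphi)$ with $E\in\Bun^0_K$ and $H^0(\Sigma,\fm_E)=0$. It is a vector bundle over the open substack of $\Bun_K^0$ on which $\pi$ is unramified.

\begin{Proposition}\label{p:dominant}
The stack $\Lambda$ is non-empty, and the Hitchin map $\Lambda\to\mathcal A$ is dominant.
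\end{Proposition}
\begin{proof}
It suffices to find $(E,\varphi)\in\Lambda$ with $\varphi$ everywhere regular. Indeed, the cokernel of $\operatorname{ad}\varphi:\fk_E\to\fm_E\otimes\omega$ is then $\bigoplus\omega^{d_i}$. The first hypercohomology of this complex surjects onto the sections of the cokernel, because $\Sigma$ is a curve. So the Hitchin map is submersive at $(E,\varphi)$.

Let $T_K$ be a maximal torus of $K$, and let $\fm_0\subset\fm$ be its fixed subspace. Then $\mathfrak t=\mathfrak t_K\oplus\fm_0$ is a Cartan subalgebra of $\fg$, and the non-zero weights $\beta$ of $T_K$ on $\fm$ have multiplicity one. For a general $T_K$-bundle $E_0$ of degree zero,
\[
\fm_{E_0}=(\fm_0\otimes\CO)\oplus\bigoplus_\beta L_\beta ,
\]
where each $L_\beta$ is a general line bundle of degree zero.

The bundle $L_\beta\otimes\omega$ has a base point at $x$ exactly when $L_\beta\cong\CO(x-y)$ for some $y$. This does not happen if $g\ge3$. If $g=2$ it happens for finitely many $x$, and we claim that distinct weights $\beta,\beta'$ have no common base point. If they are independent, this holds because $\dim\Sigma^3<\dim\operatorname{Jac}(\Sigma)^2$. Otherwise $n\beta=n'\beta'$ with $n\neq n'$, and a common base point gives a relation $(n-n')x-ny+n'y'\sim0$. The left side defines a map $\Sigma^3\to\operatorname{Jac}(\Sigma)$ which is submersive unless $y$ is $x$ or its hyperelliptic conjugate. So $\CO(x-y)$ varies in at most a curve, which proves the claim.

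Thus the evaluation map of $\fm_{E_0}\otimes\omega$ is surjective, except at finitely many points where it has corank one. The non-regular elements of $\fm$ have codimension at least two. Hence a general section $\varphi$ is everywhere regular.

It remains to deform $(E_0,\varphi)$ into $\Lambda$. A class $\xi\in H^1(\fk_{E_0})$ defines a map $[\xi,\cdot]:H^0(\fm_{E_0}\otimes\omega)\to H^1(\fm_{E_0}\otimes\omega)$. Suppose that this map is surjective and kills $\varphi$. Along a curve $E_t$ with tangent vector $\xi$, the cohomology of $\fm_{E_t}\otimes\omega$ is computed by a matrix of the form $t([\xi,\cdot]+O(t))$. So $\varphi$ extends along the curve, and $H^0(\fm_{E_t})=H^1(\fm_{E_t}\otimes\omega)^*=0$ for small $t\ne0$.

By Serre duality, we therefore need $\xi$ such that $y\mapsto[y,\xi]$ is an injective map $\fm_0\to H^1(\fm_{E_0})$ with image orthogonal to $\varphi$. Let $\alpha$ be a root of $\mathfrak t$ which is non-zero on $\fm_0$, and put $\gamma=\alpha|_{\mathfrak t_K}$. The weight spaces $\fk_\gamma$ and $\fm_\gamma$ are spanned by $e_\alpha+\theta e_\alpha$ and $e_\alpha-\theta e_\alpha$, and
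\[
[y,e_\alpha+\theta e_\alpha]=\alpha(y)(e_\alpha-\theta e_\alpha).
\]
So the components $(\xi_\gamma,\xi_{-\gamma})$ contribute to $\langle[y,\xi],\varphi\rangle$ the product of $\alpha(y)$ with a single linear form in $(\xi_\gamma,\xi_{-\gamma})$. These components range over a space of dimension $2g-2\ge2$. For each pair $\pm\gamma$, choose them to be a non-zero element of the kernel of the linear form. Then the orthogonality holds. Injectivity holds because the roots have no common zero on $\fm_0\setminus0$.
\end{proof}

\section{A lower bound for the support:\\ opers and separated variables}\label{s:lower}

We keep the assumptions of Section~\ref{s:basic}, and fix $c$, $y_j$, $V_j$ and $s$ as in Proposition~\ref{p:theta}. We also fix an irreducible representation $V_0$ of $G$ with a $K$-fixed vector $v\neq0$, which is non-trivial on each simple factor of the real form. Such a representation occurs in $\C[G/K^{\max}]$.

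Let $\Omega\subset\fa^*$ be the set of weights occurring in $v$. A non-zero element of $\fa$ generates, together with $\fk$, a subalgebra containing a whole factor of the real form, so it cannot kill $v$. Hence $\Omega$ spans $\fa^*$.

Let $\mathcal C$ be the variety of $N$-tuples $x=(x_1,\dots,x_N)$ of distinct points of $\Sigma^\circ\setminus\{y_j\}$. For $x\in\mathcal C$, put
\[
\CV_x=\bigotimes_{j=1}^m(V_j)_{y_j}\otimes\bigotimes_{i=1}^N(V_0)_{x_i}.
\]

\subsection{Opers with trivial local monodromy}
We recall some facts from \cite{BD,FG}. Let $\check{\mathfrak n}\subset\check{\mathfrak b}\subset\check\fg$ be standard, and let $f=\sum f_k$ be a principal nilpotent in the opposite nilradical. All $\cG$-opers on a given open curve have the same underlying bundle. In a coordinate they have a canonical form $\nabla=d+A\,dz$, where $A$ takes values in the Kostant slice, which lies in $f+\check{\mathfrak n}$. Let $\lambda$ be a dominant weight of $G$. An oper on the punctured disc is \emph{$\lambda$-regular} if it is gauge equivalent, by an element of $\check N((z))\lambda(z)$, to a regular connection
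\begin{equation}\label{e:lambda}
d+\Big(\sum_kz^{\langle\lambda,\check\alpha_k\rangle}f_k+\eta(z)\Big)dz,\qquad\eta\in\check{\mathfrak b}[[z]].
\end{equation}
Let $\Op_x=\Spec B_x$ be the derived scheme of opers on $\Sigma\setminus\{x_i,y_j\}$ which are $\lambda$-regular at each marked point, where $\lambda$ is the highest weight of the dual of the representation placed there. These opers extend to local systems on $\Sigma$. Their type is the class of $-\sum\lambda$ modulo the root lattice, which is $c$. The underlying classical schemes are the fibres of a scheme $\Op\to\mathcal C$ of finite type. On it we have the functions
\[
\mu_i=\Res_{x_i}\langle A,A\rangle\,dz,\qquad i=1,\dots,N.
\]
The non-degenerate invariant form on $\check\fg$ is normalized so that $\langle A,A\rangle$ corresponds to the Sugawara field under the Feigin--Frenkel isomorphism.

We use the Hecke property of localization at the critical level \cite[Corollary 15.5.9]{GLC2}, which extends the main construction of \cite{BD}. Applied to the Weyl modules of \cite{FG}, it gives the following.
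\begin{itemize}
\item[(L4)] There is a continuous $\QCoh(\LS_\cG)$-linear functor $\Loc:\QCoh(\Op_x)\to D(\Bun_G)$ which sends $\CO$ to the localization of the tensor product of the Weyl modules. Its right adjoint $\Phi_x$ is given on a right $D$-module $F$, up to a fixed shift, by
\[
\Phi_x(F)=R\Gamma(\Bun_G,\CV_x\otimes\omega_{\Bun_G}^{-1/2}\otimes F).
\]
Functions on $\Op_x$ act through the centres of the affine algebras at the marked points.
\end{itemize}
Being a right adjoint, $\Phi_x$ is linear over perfect complexes. So Theorem~\ref{t:upper} applies to it.

\begin{Lemma}\label{l:darboux}
Let $Y\subset\Op$ be an irreducible subvariety such that $(x,\mu):Y\to\mathcal C\times\C^N$ is dominant. Then the image of $Y$ in $\M_\cG$ has dimension at least $2N$.
\end{Lemma}
\begin{proof}
We compute the pullback to the smooth locus of $Y$ of the Atiyah--Bott--Goldman form. A tangent vector gives a meromorphic form $\dot A\,dz$ with values in the flat adjoint bundle. At each marked point it has a meromorphic primitive $u$, so that $\nabla u=\dot A\,dz$. We use primes for a second tangent vector. By the bilinear relations, the form is a non-zero constant multiple of $\sum\Res\langle u,\nabla u'\rangle$, summed over the marked points.

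Suppose first that a marked point does not move. By \eqref{e:lambda} we can write $u=w+\nu$ near it. Here $\nu$ has values in $\check{\mathfrak n}$, while $w$ is regular in the gauge \eqref{e:lambda} and $\nabla w$ has values in $\check{\mathfrak b}$. Then
\[
\Res\langle u,\nabla u'\rangle=\Res\langle w,\nabla w'\rangle-\Res\langle\nabla w,\nu'\rangle+\Res\langle\nu,\nabla u'\rangle=0.
\]
The first term vanishes by regularity, and the other two because $\check{\mathfrak n}$ is orthogonal to $\check{\mathfrak b}$.

At a moving point $x_i$, write $\dot A=\dot A_0-\dot x_i\,\partial_zA$, where $\dot A_0$ is the variation in the centred coordinate. Since $\nabla A=\partial_zA\,dz$, we can take $u=u_0-\dot x_iA$, and the previous computation applies to $u_0$. This leaves
\[
\Res\langle u,\nabla u'\rangle=\dot x_i'\Res\langle A,\dot A_0\rangle dz-\dot x_i\Res\langle A,\dot A_0'\rangle dz=\tfrac12(\dot\mu_i\dot x_i'-\dot\mu_i'\dot x_i).
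\]
So the form is a non-zero multiple of $\sum d\mu_i\wedge dx_i$. It has rank $2N$ at a general point of $Y$.

Let $\check Q$ be a minimal parabolic subgroup among those to which every local system of the family reduces. On some analytic open subset of $Y$, the reductions can be chosen holomorphically, and the induced local systems for the Levi quotient $\check L$ are irreducible. The invariant form on $\operatorname{Lie}\check Q$ is pulled back from $\operatorname{Lie}\check L$. So our two-form is pulled back from the orbifold of irreducible $\check L$-local systems. The map to $\M_{\check L}$ therefore has rank at least $2N$, and $\M_{\check L}\to\M_\cG$ is finite.
\end{proof}

\subsection{Gaudin operators and the theta section}
There is a canonical $\CO$-linear map from the sheaf-theoretic direct image of $\omega_{\Bun_K}$ to its direct image as a right $D$-module. So the section $s\otimes v^{\otimes N}$ of $\CL\otimes\CV_x$ defines a cohomology class $s_x$ of $\Phi_x(\CP_K^0)$. Let $U$ be as in (L3). We write $s_x|_U$ for the image of $s_x$ in the cohomology of
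\[
\Phi_x(j_*j^*\CP^0_K)=R\Gamma(U,\CV_x\otimes\omega_{\Bun_G}^{-1/2}\otimes\CP_K^0).
\]

\begin{Lemma}\label{l:free}
For $x$ in a non-empty analytic open subset of $\mathcal C$, no non-zero polynomial in $\mu_1,\dots,\mu_N$ annihilates $s_x|_U$.
\end{Lemma}
\begin{proof}
On the generating subspace of a Weyl module, the residue of the Sugawara field acts as $\sum_a(J^az^{-1})J_a$, where $J^a$ and $J_a$ are dual bases of $\fg$. The element $J^az^{-1}$ acts by a vector field whose pairing with a Higgs field $\varphi$ is $(J^a,\varphi(x_i))$, where we trivialize $\omega$ by $dz$. So $\mu_i$ acts as a first order differential operator. Up to a common sign, its symbol is the action of $\varphi(x_i)$ on the factor $(V_0)_{x_i}$.

Let $E\in\Bun_K^0$ satisfy $H^0(\fm_E)=0$, $s(E)\neq0$ and $\pi(E)\in U$. These are non-empty open conditions. Since $\pi$ is separated, and unramified at $E$, there is a smooth chart of $\Bun_G$ over which the branch of $\pi$ through $E$ splits off as a closed embedding. On this chart, $\CP_K^0$ has the $D$-module of delta functions along the branch as a direct summand. Filter it by the order of normal derivatives. The associated graded consists of the polynomial functions on the conormal bundle, twisted by a line bundle. The class $s_x$ has order zero and symbol $s\otimes v^{\otimes N}$.

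Suppose that a non-zero polynomial with top homogeneous part $P$ kills $s_x|_U$. Taking symbols gives
\[
P(\varphi(x_1),\dots,\varphi(x_N))\,v^{\otimes N}=0\qquad\text{for all }\varphi\in H^0(\fm_E\otimes\omega).
\]
Suppose that $\varphi(x_i)$ is conjugate under $K$ to $t_i\in\fa$. Since $v$ is fixed by $K$, we may replace $\varphi(x_i)$ by $t_i$ and project to weight spaces. We obtain
\begin{equation}\label{e:symbol}
P(\varpi_1(t_1),\dots,\varpi_N(t_N))=0\qquad\text{for all }\varpi_1,\dots,\varpi_N\in\Omega.
\end{equation}

By Proposition~\ref{p:dominant}, these Higgs fields cover a dense open subset of $\mathcal A$. Choose a general point $a_0$ of it, and a small disc in $\Sigma^\circ\setminus\{y_j\}$ on which $a_0$ avoids the discriminant of $\fa\to\fa/W$. For $a$ near $a_0$ and $y$ in the disc, the point $a(y)\in\fa/W$ lifts to $t(a,y)\in\fa$, holomorphically in $(a,y)$.

The differentials at $a_0$ of the functions $a\mapsto\varpi(t(a,y))$ span $\mathcal A^*$. Indeed, $\Omega$ spans $\fa^*$, so a tangent vector killed by all of them vanishes on the disc and hence on $\Sigma$. So we can choose $N$ pairs $(\varpi_i,x_i)$ for which these functions are local coordinates on $\mathcal A$. This condition is open in $x$, so it holds on a non-empty open subset of $\mathcal C$. For such $x$, equation \eqref{e:symbol} says that $P$ vanishes on an open subset of $\C^N$, a contradiction.
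\end{proof}

\subsection{Distinguished local systems}
We can now combine the two lemmas with the upper bound.

\begin{Theorem}\label{t:basic}
Let $G$ be simply connected, let the real form be basic, and let $c$ be a character of $Z(G)$ which is trivial on $Z(G)\cap K$. Then $\iota(\M^c_\cH)$ is non-empty and irreducible of dimension $2N$. The irreducible local systems of type $c$ distinguished by $\CP_K^0$ are Zariski dense in it.
\end{Theorem}
\begin{proof}
By \eqref{e:dim} and \eqref{e:basic}, the reducible points of $\iota(\M_\cH)$ form a closed subset of dimension less than $2N$. Let $X\subset\Op$ be its preimage. By Lemma~\ref{l:darboux}, $X$ does not dominate $\mathcal C\times\C^N$. So there is a Zariski dense set of $x\in\mathcal C$ for which Lemma~\ref{l:free} holds and $\mu(X\cap\Op_x)$ is not dense in $\C^N$. Fix such an $x$.

By Lemma~\ref{l:free}, the zero set of the annihilator of $s_x|_U$ in $H^0(B_x)$ has an irreducible component $Y$ which dominates $\C^N$. Theorem~\ref{t:upper}, applied to $\Phi_x$ and the class $s_x$, shows that $Y$ maps into $\iota(\M_\cH)$. Since $Y\not\subset X$, the general point of $Y$ is an irreducible local system.

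Choose a polynomial ring $B'$ in finitely many variables and a map $B'\to B_x$ which is surjective on $H^0$. Regard $\mathsf F=\Phi_x(j_*j^*\CP_K^0)$ as a complex of $B'$-modules. Its localization at the prime of $Y$ is non-zero. Let $\mathfrak p$ be minimal among the primes contained in that one with $\mathsf F_{\mathfrak p}\ne0$. It defines an irreducible subvariety $Y'$ with $Y\subset Y'\subset\Op_x$. The cohomology of $\mathsf F_{\mathfrak p}$ is non-zero and $\mathfrak p$-power torsion. Taking the Koszul complex on a regular system of parameters, we see that the derived fibre of $\mathsf F$ at $\mathfrak p$ is non-zero.

Since $U$ is quasi-compact, the cohomology of $\mathsf F$ has countable dimension over $\C$. So $\mathsf F$ has a free resolution of countable rank. This resolution and $Y'$ are defined over a countable algebraically closed subfield of $\C$. At every closed point $\chi\in Y'$ which is generic over that subfield, the derived fibre of $\mathsf F$ is non-zero. Such points are Zariski dense in $Y'$, and we keep those whose local system $\sigma$ is irreducible.

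For such a point put $F=\Loc(B_x\otimes_{B'}\C_\chi)$. By linearity of $\Loc$, the support of $F$ lies in $\{\sigma\}$. So $F$ is cuspidal by Lemma~\ref{l:support}(2), and (L3) gives
\[
\RHom(F,\CP_K^0)=\RHom(F,j_*j^*\CP_K^0)=\RHom_{B'}(\C_\chi,\mathsf F)\neq0 .
\]
Hence $\sigma$ is distinguished.

Letting $x$ vary, we find that the opers with irreducible distinguished local system have dense image in $\mathcal C\times\C^N$. Apply Lemma~\ref{l:darboux} to a dominant component of their closure. It shows that the closure of the set of distinguished local systems of type $c$ has dimension at least $2N$. By Theorem~\ref{t:upper}, this closure lies in $\iota(\M_\cH^c)$. That set is therefore non-empty, and it is irreducible of dimension $2N$ by \eqref{e:dim} and \eqref{e:basic}.
\end{proof}

\section{The dual brane for arbitrary real forms}\label{s:general}

In this section $G$ is any connected semisimple group and $K$ is any symmetric subgroup.

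\subsection{Reduction to a basic real form}

\begin{Lemma}\label{l:levi}
There is a cocharacter $\nu$ of $K^\circ$ whose centralizer $M\subset G$ has the following properties:
\begin{enumerate}
\item $\fa\subset\operatorname{Lie}M$, and the little Weyl group of $(M,\theta)$ is $W$;
\item $Z(M)^\circ\subset K$;
\item the real form defined by $\theta$ on the derived group of $M$ is basic.
\end{enumerate}
\end{Lemma}
\begin{proof}
Let $L=Z_G(\fa)$. Its derived group lies in $K^\circ$. Choose a Borel subgroup and a maximal torus of $[L,L]$, and let $\nu_0$ be the sum of the positive coroots. Each $w\in W$ has a representative in $N_{K^\circ}(\fa)$. After multiplying by an element of $[L,L]$, we may assume that it preserves the Borel subgroup and the torus. It then lies in the connected group $Z_{K^\circ}(\nu_0)$. So $Z_G(\nu_0)$ satisfies (1).

The centralizer of $\fa$ in $Z_G(\nu_0)$ is the torus $Z_L(\nu_0)$, so the real form of $Z_G(\nu_0)$ is quasi-split. In each factor $\mathfrak{su}(p+1,p)$, pass to the subalgebra $\mathfrak s(\mathfrak u(p,p)\oplus\mathfrak u(1))$ containing the corresponding part of $\fa$. This subalgebra is the centralizer of a torus of $K^\circ$ and has the same little Weyl group. We arrive at the centralizer $M$ of a torus of $K^\circ$ which satisfies (1) and (3). Let $\nu$ be a general cocharacter of this torus. The intersection of $\fm$ with the centre of $\operatorname{Lie}M$ lies in $\fa^W=0$, which gives (2).
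\end{proof}

Let $M_1$ be the simply connected cover of the derived group of $M$, and let $K_1\subset M_1$ be the preimage of $K$. By Lemma~\ref{l:levi}(2), we have $M/(M\cap K)=M_1/K_1$. The pair $(M_1,K_1)$ is basic and has the same number $N$ as $(G,K)$. We write $\cH_1\subset\cM_1$ for its Nadler group.

Let $Q$ be the parabolic subgroup on whose Lie algebra $\nu$ has non-negative weights. Fix $y\in\Sigma$, and let $\phi_n:\Bun_{M_1}\to\Bun_M$ be extension of the structure group followed by the twist by $\nu(\CO(ny))$.

\begin{Proposition}\label{p:summand}
Let $U_1\subset\Bun_{M_1}$ be a quasi-compact open substack. For $n\gg0$, a shift of $\CP^0_{K_1}|_{U_1}$ is a direct summand of $\phi_n^!\CT(\CP_K)|_{U_1}$.
\end{Proposition}
\begin{proof}
By base change, $\phi_n^!\CT(\CP_K)|_{U_1}$ is the direct image of $\DD_{\mathcal Y}$, where
\[
\mathcal Y=U_1\times_{\Bun_M}\Bun_Q\times_{\Bun_G}\Bun_K .
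\]
A point of $\mathcal Y$ gives a $K$-bundle $E$ and a section of the associated bundle with fibre $G/Q$. Let $\mathfrak u\subset\fg_E$ be the corresponding bundle of nilradicals. Since $U_1$ is quasi-compact, there is a constant $C$, independent of $n$, such that the Harder--Narasimhan slopes of $\mathfrak u$ are at least $n-C$ and those of $\fg_E/\mathfrak u$ are at most $C$. For $n>2C$ we get $\Hom(\mathfrak u,\fg_E/\mathfrak u)=0$. Hence the automorphism $\theta$ of $\fg_E$ preserves $\mathfrak u$, and the section takes values in $(G/Q)^\theta$.

The $K$-orbits in $(G/Q)^\theta$ are open and closed, since $\fk$ surjects onto each tangent space. So the sections with values in $K/(Q\cap K)$ form an open and closed part of the reduced stack of $\mathcal Y$. This part is $U_1\times_{\Bun_M}\Bun_{Q\cap K}$.

The map $Q\cap K\to M\cap K$ is surjective with unipotent kernel. So $\Bun_{Q\cap K}\to\Bun_{M\cap K}$ is a tower of torsors under vector bundle stacks, and it sends $\DD$ to $\DD$ up to a locally constant shift. Finally, $Z(M)^\circ$ acts trivially on $M/(M\cap K)=M_1/K_1$, so
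\[
U_1\times_{\Bun_M}\Bun_{M\cap K}=U_1\times_{\Bun_{M_1}}\Bun_{K_1}.
\]
The part lying over $\Bun^0_{K_1}$ gives the required summand.
\end{proof}

\subsection{The support}
We now have all the ingredients of the main result.

\begin{Theorem}\label{t:main}
Let $G$ be a connected complex semisimple group, $K$ a symmetric subgroup, and $\cH\subset\cG$ the Nadler group of the corresponding real form. On any compact Riemann surface of genus $g\ge2$, the support of the dual brane $\LL(\CP_K)$ is
\[
\Supp\CP_K=\bigsqcup_{c}\iota(\M_\cH^c),
\]
where $c$ runs over the characters of $Z(G)$ which are trivial on $Z(G)\cap K$. For each such $c$, the space $\M^c_\cH$ is a single connected component of $\M_\cH$. If $G$ is adjoint, the support is $\iota(\M_\cH)$.
\end{Theorem}
\begin{proof}
By Theorem~\ref{t:upper}, the support lies in $\iota(\M_\cH)$. Put $Z_K=Z(G)\cap K$. By base change, $\CP_K$ is the pullback of $\CP_{K/Z_K}$ from $\Bun_{G/Z_K}$. By Lemma~\ref{l:support}(3), every point of the support has type in $\Hom(Z(G)/Z_K,\C^*)$. This proves one inclusion.

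Conversely, let $c$ be trivial on $Z_K$. We have $Z(M)=Z(G)Z(M)^\circ$ and $Z(M)^\circ\subset K$. So $c$ extends uniquely to a character $c_M$ of $Z(M)$ which is trivial on $Z(M)\cap K$. Its pullback $c_1$ to $Z(M_1)$ is trivial on $Z(M_1)\cap K_1$.

Take for $U_1$ the substack given by (L3) for $M_1$. The eigensheaves $F_\sigma$ on $\Bun_{M_1}$ are $!$-extended from $U_1$. So by Proposition~\ref{p:summand}, a local system distinguished by $\CP_{K_1}^0$ is also distinguished by $\phi_n^!\CT(\CP_K)$. By Theorem~\ref{t:basic}, the support of the latter contains $X_1=\iota(\M^{c_1}_{\cH_1})$, which is irreducible of dimension $2N$.

Let $X_M\subset\M_\cM$ be the preimage of $\Supp\CP_K$. It has dimension at most $2N$. Central translations do not change its image in $\M_{\cM_1}$. So by Lemma~\ref{l:support}(2) and (3), the closure of that image contains $X_1$. Hence some irreducible component $X$ of $X_M$ has dimension $2N$ and maps dominantly to $X_1$. Its image in $\M_\cG$ is closed, irreducible and of dimension $2N$. So this image is $\iota(\M')$ for a component $\M'$ of $\M_\cH$, and $\iota(\M')\subset\Supp\CP_K$.

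The type of a point of $X$ is a torsion element of $\pi_1(\cM)$, that is, a character of $\pi_0(Z(M))$. It pulls back to $c_1$, and $Z(M_1)\to\pi_0(Z(M))$ is onto. So it equals $c_M$, and $\M'\subset\M_\cH^c$.

It remains to show that $\pi_1(\cH)\to\pi_1(\cG)$ is injective. Let $\Gamma\subset\cM$ be the Zariski closure of the monodromy at a very general point of $X$. It is conjugate in $\cG$ to $\cH$, and its image in $\cM_1$ is conjugate to $\cH_1$. These two groups have the same dimension, so $\Gamma\to\cH_1$ is an isogeny. By \eqref{e:basic}, the map $\pi_1(\Gamma)\to\pi_1(\cM_1)$ is injective. So $\pi_1(\Gamma)$ injects into $\pi_1([\cM,\cM])=\Hom(\pi_0(Z(M)),\C^*)$. This group injects into $\pi_1(\cG)$, because $Z(G)\to\pi_0(Z(M))$ is onto. Hence $\M'=\M_\cH^c$.
\end{proof}

\subsection{Periods of Hecke eigensheaves}
For irreducible $\sigma$, the eigensheaf $F_\sigma$ is holonomic \cite{AGKRRV}. By adjunction, $\RHom(F_\sigma,\CP_K)$ is dual to the \emph{period} $H_c^*(\Bun_K,\pi^*F_\sigma)$.

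\begin{Theorem}\label{t:periods}
Let $\sigma$ be an irreducible $\cG$-local system. Then $H^*_c(\Bun_K,\pi^*F_\sigma)\ne0$ if and only if $\sigma$ reduces to $\cH$ and $c(\sigma)$ is trivial on $Z(G)\cap K$.
\end{Theorem}
\begin{proof}
By Theorem~\ref{t:main}, we must show that every irreducible point of $\Supp\CP_K$ is distinguished. We do this by replacing $\CP_K$ with an object whose transform is a perfect complex on the irreducible locus.

Let $\rho$ be the projection to $\Bun_G$ from the stack of bundles with level structure at a point, of order so large that $\rho^{-1}(U)$ is a scheme. Up to a shift, $\rho_!\C$ is the Koszul complex of the generators $u_1,\dots,u_l$ of $H^*(BG)$. For $F\in D(\Bun_G)$, let $F^\sharp$ be the Koszul complex of the action of these classes on $F$.

The subcategory $e_{\rm irr}\star D(\Bun_G)$ is the category of quasi-coherent sheaves on a smooth Deligne--Mumford stack of finite type. A compact object $C$ of this subcategory has bounded $\operatorname{Ext}^*(C,C)$. So the classes $u_i$, which have positive degree, act nilpotently on $C$. It follows that, for every $F$,
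\begin{equation}\label{e:sharp}
\RHom(C,F)=0\iff\RHom(C,F^\sharp)=0.
\end{equation}
Since $F^\sharp$ is a finite extension of shifts of $F$, the operation $\sharp$ commutes with each localization $e_O\star$. Applying \eqref{e:sharp} to $e_O\star\CP_K$, we see that $\CP_K$ and $\CP_K^\sharp$ have the same support in the irreducible locus.

The object $j_!j^*\CP_K^\sharp$ is compact, because it is the $!$-pushforward of a bounded holonomic complex on a scheme of finite type. The cone of its map to $\CP_K^\sharp$ vanishes on $U$. By (L3) this cone has no maps to cuspidal objects, so it is killed by $e_{\rm irr}$. Hence $\LL(\CP_K^\sharp)$ is a perfect complex on the irreducible locus. If $\sigma$ lies in its support, then $\RHom(F_\sigma,\CP_K^\sharp)\ne0$. By \eqref{e:sharp} with $C=F_\sigma$, the point $\sigma$ is distinguished.
\end{proof}

\section{Concluding remarks}\label{s:remarks}

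\subsection{$SO(p+q,p)$-Higgs bundles}
Let $p,q\geq1$, $G=SO(2p+q,\C)$ and $K=S(O(p+q,\C)\times O(p,\C))$. If $q$ is odd, $G$ is adjoint. If $q$ is even, the centre $\{\pm1\}$ lies in $K$, and the type of a local system is its second Stiefel--Whitney class. Theorem~\ref{t:main} thus settles the part of the conjecture of \cite{BS2} which concerns supports.

\begin{Corollary}
The support of the brane dual to the $SO(p+q,p)$-Higgs bundles is:
\begin{itemize}
\item for $q$ odd, the image of $\M_{Sp(2p,\C)}$ in $\M_{Sp(2p+q-1,\C)}$;
\item for $q$ even, the image in $\M_{SO(2p+q,\C)}$ of the component of $\M_{SO(2p+1,\C)}$ with $w_2=0$.
\end{itemize}
\end{Corollary}

The other component does occur for the connected group $SO_0(p+q,p)$ when $q$ is even and $p$ is odd, since then $-1\notin K$.

\subsection{The sheaf on the dual brane}
For $SO(p+q,p)$, the basic real form of Lemma~\ref{l:levi} is $\mathfrak{so}(p+1,p)$ or $\mathfrak{so}(p+2,p)$, according to the parity of $q$. Proposition~\ref{p:summand} shows that the period sheaf of this form reappears in a constant term for every $q$ of that parity. This explains why the support depends on $q$ only through its parity. Baraglia and Schaposnik also conjecture that the hyperholomorphic sheaf on the support is independent of $q$. We have not determined that sheaf, and this part of their conjecture is not addressed here.

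\end{document}
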